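\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.8cm,right=2.8cm,top=2cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmin}{Theorem}
\newtheorem*{corin}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\e}{\mathfrak{e}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{On periods of cusp forms over subfields}
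\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F/k$ be an extension of number fields and $\Pi$ a cuspidal representation of $\GL_n(\A_F)$. For quadratic extensions, and for cubic ones if $n=2$, an $L$-function can force the period of $\Pi$ over $\GL_n(\A_k)$ to vanish. We show that for two large classes of extensions the central character is the only obstruction. More precisely, $\Pi$ pairs non-trivially with every non-zero bounded function on $\GL_n(k)\backslash\GL_n(\A_k)$ having the appropriate central character, provided that $F$ has a proper subfield of degree at least $3$ over $k$. For $n=2$ the same holds whenever $F/k$ has a proper intermediate field, and for all extensions of degree at least $71$. We deduce that, in degree at least $71$, the translates of a single Hilbert cuspidal eigenform, restricted to the diagonal, span all elliptic cusp forms of the corresponding weight and central character.
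\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}
Periods over subgroups are one of the main ways of detecting special automorphic representations. Let $F/k$ be an extension of number fields of degree $d$, let $n\geq 2$, and let $\Pi$ be a cuspidal automorphic representation of $\GL_n(\A_F)$ whose central character is trivial on $\A_k^\times$. One says that $\Pi$ is \emph{distinguished} if
\begin{equation}\label{eqperiod}
\int_{\A_k^\times\GL_n(k)\backslash \GL_n(\A_k)}\varphi(h)\,dh\neq 0\qquad\text{for some }\varphi\in\Pi .
\end{equation}
The problem is to decide which $\Pi$ have this property.

For $d=2$ the answer goes back to Harder--Langlands--Rapoport \cite{HLR}, who needed it for the Tate conjecture on Hilbert modular surfaces, and to Flicker \cite{Fli}: distinction is governed by a pole of the Asai $L$-function, and it forces $\Pi$ to be conjugate self-dual. For $d=3$ and $n=2$ it is governed by local root numbers and by the central value of a triple product $L$-function. This is Jacquet's conjecture, proved by Harris--Kudla \cite{HK} for the split cubic algebra and extended to cubic fields by Prasad--Schulze-Pillot \cite{PSP} and Ichino \cite{Ich}. In both cases the local spaces of invariant linear forms have dimension at most one, and the period is related to an Euler product.

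For $d\geq 4$ the subgroup is no longer spherical and no such formula is available. The restriction arguments of Burger--Sarnak \cite{BS} and Harris--Li \cite{HL} show that $\Pi$ pairs with \emph{some} automorphic representation of the subgroup having prescribed local behaviour. They do not allow one to fix that representation, and we are not aware of an earlier criterion for (\ref{eqperiod}) for fields of degree $d\geq4$. In this paper we solve the problem in the following cases, allowing moreover an arbitrary bounded weight in the integral.

\begin{thmin}[Theorems \ref{thmA} and \ref{thmB}]
Assume one of the following:
\begin{itemize}
\item[(a)] there is a field $k\subset E\subsetneq F$ with $[E:k]\geq 3$;
\item[(b)] $n=2$ and there is a field $k\subset E\subsetneq F$ with $[E:k]=2$;
\item[(c)] $n=2$ and $[F:k]\geq 71$.
\end{itemize}
Let $\Pi$ be any cuspidal automorphic representation of $\GL_n(\A_F)$, with unitary central character $\omega$. Let $\beta$ be a non-zero element of $L^\infty(\GL_n(k)\backslash\GL_n(\A_k))$ on which $\A_k^\times$ acts by $\omega^{-1}$. Then there exists $\varphi\in\Pi$ with
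\[
\int_{\A_k^\times\GL_n(k)\backslash \GL_n(\A_k)}\varphi(h)\beta(h)\,dh\neq 0 .
\]
In particular, if $\omega$ is trivial on $\A_k^\times$, then $\Pi$ is distinguished.
\end{thmin}

One may take for $\beta$ any cusp form with the right central character. No hypothesis is made on the ramification or on the archimedean components of $\Pi$. The theorem applies to all Galois extensions of composite degree, except for degree $4$ when $n\geq3$. For these extensions, therefore, the period (\ref{eqperiod}) detects no Galois symmetry of $\Pi$.

We do not treat every extension. For $n=2$ and $d\geq 4$, the cases left open are those with $d\leq 70$ and no proper intermediate field. For $n\geq 3$ we only treat case (a).

In case (c) the proof also controls the archimedean vector, which gives the following.

\begin{corin}[Corollary \ref{corhilbert}]
Let $F$ be totally real of degree $d\geq 71$ over $\Q$, and let $\Pi$ be generated by a holomorphic Hilbert cuspidal eigenform of weight $(k_1,\dots,k_d)$. Every holomorphic cusp form on $\GL_2(\A_\Q)$ of weight $k_1+\dots+k_d$ and central character $\omega|_{\A_\Q^\times}$, of any level, is the restriction of a holomorphic form in $\Pi$.
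\end{corin}

\subsection*{Strategy and organisation of the paper}
In \S\ref{secglobal} we recall the facts on automorphic forms that we need.

Cases (a) and (b) are proved in \S\ref{secimprimitive}. Multiplicity one is not available for the pair of groups, but it holds for the $L^2$-spectrum of the intermediate group $\GL_n(\A_E)$. Combining it with the non-vanishing of a global zeta integral, we show that the restrictions of forms in $\Pi$ approximate, in the $L^2$-norm, all sufficiently regular pseudo-Eisenstein series on $\GL_n(\A_E)$. The period is not continuous for this norm. We show that it becomes so after smoothing and projecting to a suitable Bernstein component at one place. It then remains to exhibit one pseudo-Eisenstein series in that component with non-zero period.

Case (c) is proved in \S\ref{seclarge}, using the local computations of \S\ref{seclocal}. We average $\varphi$ against a character over a unipotent ball of radius $R$ at a finite place. The resulting function is concentrated near closed horocycles, and their contribution to the period is $R^{-3}$ times an integral of Whittaker functions. Everything else is $O(R^{-0.0425\,d})$, which is smaller when $d\geq 71$. The local vectors are a form of Howe vectors (see \cite{Bar}), and the estimate away from the cusp follows Venkatesh's method for twisted horocycle averages \cite[\S3]{Ven}.

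\section{Automorphic forms on \texorpdfstring{$\GL_n$}{GLn}}\label{secglobal}
\subsection{Notation}
We write $G=\GL_n$, with centre $Z$ and upper triangular Borel subgroup $B=TN$. The simple roots are $\alpha_1,\dots,\alpha_{n-1}$, and $Q_i$ is the standard parabolic of type $(i,n-i)$. For a number field $L$ we let
\[
X_L=Z(\A_L)G(L)\backslash G(\A_L).
\]
We put $\A=\A_k$ and, for a place $v$ of $k$, $L_v=L\otimes_k k_v$. Right translation and convolution are denoted by $\mathsf R$, and $\Phi_P$ is the constant term of $\Phi$ along a parabolic $P$. We fix a non-trivial character $\psi_k$ of $k\backslash\A$ and let $\psi=\psi_k\circ\tr_{F/k}$.

We identify $\Pi$ with its space of smooth vectors. These are rapidly decreasing modulo the centre. A Siegel set over a subfield $L\subset F$ is contained in a Siegel set over $F$, so their restrictions to $G(\A_L)$ are rapidly decreasing too. For $\beta$ as in the Introduction and any bounded continuous $\Phi$ on $G(k)\backslash G(\A)$ with central character $\omega$, we write
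\[
\mathcal P_\beta(\Phi)=\int_{X_k}\Phi(h)\beta(h)\,dh .
\]
\begin{defi}
We call $\beta$ \emph{regularised} if it is continuous and right invariant under a compact open subgroup of $G(\A_f)$.
\end{defi}
\begin{rmk}\label{rmkreg}
The set of $\beta$ such that $\mathcal P_\beta$ vanishes on $\Pi$ is stable under right translation and under convolution by $C_c^\infty(G(\A))$. Hence, if it contains a non-zero element, it contains a regularised one with $\beta(1)=1$.
\end{rmk}

\subsection{Reduction theory and constant terms}
For $g$ in a Siegel set, $\alpha_i(g)$ denotes the idelic norm of $\alpha_i$ on the torus part of $g$. Let $E$ be an intermediate field. The first result is the usual approximation by the constant term.
\begin{prop}[{\cite[\S I.2]{MW}}]\label{propct}
Let $f\in C_c^\infty(G(\A_E))$. There is $r>0$ such that, for all $A>0$, all $\Phi\in L^2(X_E,\omega)$ and all $g$ in a fixed Siegel set, $\Phi'=\mathsf R(f)\Phi$ satisfies
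\[
|\Phi'(g)|\ll\|\Phi\|_2\max_j\alpha_j(g)^r,\qquad
|\Phi'(g)-\Phi'_{Q_i}(g)|\ll_A\|\Phi\|_2\,\alpha_i(g)^{-A}\max_j\alpha_j(g)^r .
\]
\end{prop}
The second is the partition of Langlands and Arthur. Let $K$ be the standard maximal compact subgroup of $G(\A)$.
\begin{prop}[{\cite[Lemma 6.4]{Art}}]\label{proppart}
The space $X_k$ is the disjoint union, over the standard parabolics $P=M_PN_P$, of sets $Z(\A)P(k)\backslash D_P$ of the following form. We have $D_P=N_P(\A)M_P(k)\Omega_PA_P^+K$, where $\Omega_P\subset M_P(\A)^1$ is relatively compact and $A_P^+$ is a translate of the positive chamber in the connected real split centre of $M_P$.
\end{prop}

\subsection{Multiplicity one}
Let $\chi=(\chi_1,\dots,\chi_n)$ be a unitary character of $T(E)\backslash T(\A_E)$ which agrees with $\omega$ on $Z(\A_E)$. We call it \emph{regular} if the $\chi_i$ have pairwise distinct restrictions to the id\`eles of norm one. Let $L^2_\chi\subset L^2(X_E,\omega)$ be the summand attached to the cuspidal datum $(T,\chi)$, and let $I(\chi,\lambda)$ be the principal series, with $\lambda\in i\mathbb R^{n-1}$.

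The following is a consequence of the Langlands decomposition \cite{MW}, the description of the discrete spectrum \cite{MWres}, and the classification theorem of \cite{JS}. Together these show that $L^2(X_E,\omega)$ is multiplicity free.
\begin{thm}[Multiplicity one]\label{thmmult}
For regular $\chi$, integration against Eisenstein series identifies $L^2_\chi$ with $\int^\oplus I(\chi,\lambda)\,d\lambda$. The orthogonal projection onto any closed $G(\A_E)$-stable subspace of $L^2(X_E,\omega)$ preserves $L^2_\chi$, and acts on it as multiplication by the characteristic function of a measurable set of $\lambda$.
\end{thm}

\section{Non-vanishing of periods (imprimitive case)}\label{secimprimitive}
In this section $k\subsetneq E\subsetneq F$, and either $[E:k]\geq3$ (case (a)) or $n=[E:k]=2$ (case (b)).

\subsection{Restriction to the intermediate field}
For $\varphi\in\Pi$ we write $\varphi_{B,E}(g)=\int_{N(E)\backslash N(\A_E)}\varphi(ug)\,du$.
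\begin{lemma}\label{lemtorus}
Let $b\neq0$ be a continuous function on $T(E)\backslash T(\A_E)$, on which $Z(\A_E)$ acts by $\omega^{-1}$, with compact support modulo $Z(\A_E)$. Then for some $\varphi\in\Pi$
\[
\int_{Z(\A_E)T(E)\backslash T(\A_E)}\varphi_{B,E}(t)\,b(t)\,dt\neq0 .
\]
\end{lemma}
\begin{proof}
Assume that the integral always vanishes. Let $N'=[N,N]$, fix a finite place $v$, and let $U_j$ be an increasing sequence of compact open subgroups exhausting $N'(F_v)$. For $g\in B(\A_F)$ we have
\[
\avg_{u\in U_j}\varphi(gu)\longrightarrow\varphi'(g):=\int_{N'(F)\backslash N'(\A_F)}\varphi(ug)\,du .
\]
Indeed, any weak limit of the measures on $N'(F)\backslash N'(\A_F)$ defined by $gU_jg^{-1}$ is $N'(F_v)$-invariant. It is therefore the Haar measure, because $N'(F_v)$ is a direct factor of $N'(\A_F)$ and $N'(F)N'(F_v)$ is dense. By bounded convergence, the integral still vanishes with $\varphi'$ in place of $\varphi$.

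For $x\in(\A_F^\times)^{n-1}$ let $t_x$ be the diagonal matrix with last entry $1$ and $\alpha_i(t_x)=x_i$. Let $W$ be the Whittaker function of $\varphi$ with respect to $\psi$. By Fourier expansion on $N/N'$ and cuspidality,
\[
\varphi'(g)=\sum_{\mu\in(F^\times)^{n-1}}W(t_\mu g),
\]
with absolute and locally uniform convergence. Integration over $N(E)\backslash N(\A_E)$ retains the $\mu$ with $\tr_{F/E}\mu_i=0$ for all $i$. Let $\mathcal M$ be a set of representatives of these $\mu$ modulo $(E^\times)^{n-1}$; it is non-empty since $F\neq E$. Applying the vanishing to $\mathsf R(u)\varphi$ for $u\in N(\A_F)$, we find
\[
\sum_{\mu\in\mathcal M}\int_{(\A_E^\times)^{n-1}}\psi\Big(\sum_i\mu_ix_iu_{i,i+1}\Big)W(t_{\mu x})\,b(t_x)\,d^\times x=0 .
\]
Thus the pushforward of the finite measure $W(t_{\mu x})b(t_x)d^\times x$ under $(\mu,x)\mapsto\mu x\in\A_F^{n-1}$ has zero Fourier transform. This map is injective, because $F\cap\A_E=E$. Hence $W(t_{\mu x})b(t_x)=0$ for all $\mu$, $x$ and $\varphi$. This is absurd, as $\Pi$ is generic.
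\end{proof}

\begin{prop}\label{propclosure}
Let $V$ be the closure in $L^2(X_E,\omega)$ of the restrictions of the forms in $\Pi$. Then $V\supset L^2_\chi$ for every regular $\chi$.
\end{prop}
\begin{proof}
Let $K_E$ be the standard maximal compact subgroup of $G(\A_E)$. For a $K_E$-finite flat section $\xi$ of $I(\chi^{-1},\lambda)$, consider the zeta integral
\[
J(\varphi,\xi,\lambda)=\int_{X_E}\varphi(g)\,\mathrm{Eis}(g,\xi,\lambda)\,dg .
\]
It is meromorphic in $\lambda\in\mathbb C^{n-1}$. For $\operatorname{Re}\lambda$ large it unfolds to
\[
\int_{K_E}\xi(\kappa)\int_{Z(\A_E)T(E)\backslash T(\A_E)}\varphi_{B,E}(t\kappa)\,\chi^{-1}(t)\,|t|^{\lambda}\delta_B^{-1/2}(t)\,dt\,d\kappa .
\]
Suppose that $J$ vanishes for all $\varphi,\xi,\lambda$. Then so does the inner integral at $\kappa=1$. By Mellin inversion, this contradicts Lemma \ref{lemtorus} for $b$ equal to $\chi^{-1}$ times a smooth compactly supported function of the $|\alpha_i(t)|$.

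Hence some $J(\varphi,\xi,\cdot)$ is non-zero almost everywhere on $i\mathbb R^{n-1}$. The component in $L^2_\chi$ of the restriction of $\varphi$ is then non-zero for almost all $\lambda$, and it is fixed by the projection onto $V$. By Theorem \ref{thmmult} this projection is the identity on $L^2_\chi$.
\end{proof}

\subsection{Continuity of the period}\label{seccont}
We fix a regularised $\beta$, and in case (b) a generator $x$ of $E/k$. Choose a finite place $p$ of $k$ such that $\beta$ is fixed by $G(\Oo_p)$ and $\omega$ is unramified above $p$. In case (b) we also require that $p$ be inert in $E$ and that $\Oo_{E_p}=\Oo_p[x]$.

Let $w\mid p$ be a place of $E$, and $\eta$ a character of $\Oo_w^\times$ whose restriction to $\Oo_p^\times$ has order greater than $n^2$. In case (b) we take $\eta$ factoring through the norm to $k_p$. Let $\chi_p$ be the character of $T(\Oo_{E_p})$ which is trivial at the places other than $w$, and at $w$ is
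\[
\big(\eta,\eta^2,\dots,\eta^{n-1},\eta^{-n(n-1)/2}\big).
\]
These $n$ characters are distinct and their product is trivial. The product of any non-empty proper subset of them is non-trivial on $\Oo_p^\times$.

Let $\e$ be the idempotent of the Bernstein centre of $G(E_p)$ attached to the principal series component defined by $\chi_p$. Recall that convolution by $\e$ preserves $C_c^\infty(G(E_p))$; see \cite{Ber}.

\begin{prop}\label{propcont}
Let $f\in C_c^\infty(G(\A_E))$ with $\e*f=f$. For all bounded $\Phi\in L^2(X_E,\omega)$,
\[
|\mathcal P_\beta(\mathsf R(f)\Phi)|\ll_{f,\beta}\|\Phi\|_2 .
\]
\end{prop}
\begin{proof}
Write $\Phi'=\mathsf R(f)\Phi$ and split the integral according to Proposition \ref{proppart}. The piece $P=G$ is relatively compact, so it contributes $O(\|\Phi\|_2)$ by Proposition \ref{propct}.

For $P\neq G$, split $D_P$ into sets $D_{P,i}$ according to the first index $i$ for which $\alpha_i$, among the simple roots not in $M_P$, is largest on the $A_P^+$-component. Then $Q=Q_i$ contains $P$. Each point of $P(k)\backslash D_{P,i}$ has a representative $h$ in a fixed Siegel set of $G(\A_E)$ with $\alpha_i(h)\gg\max_j\alpha_j(h)$. By Proposition \ref{propct}, up to an error $O(\|\Phi\|_2)$ we may replace $\Phi'$ on this piece by its constant term $\Phi'_Q$, taken over $E$. We are left with
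\begin{equation}\label{eqpiece}
\int_{Z(\A)N_Q(\A)P(k)\backslash D_{P,i}}\Phi'_Q(h)\,\beta_Q(h)\,dh,
\end{equation}
where $\beta_Q$ is the constant term over $k$. This converges absolutely since $\Phi$ is bounded. We claim that it is zero.

For $t\in\Oo_p^\times$ let $z(t)=\operatorname{diag}(t1_i,1_{n-i})$. This element lies in $K$ and is central in $M_Q$. By the Iwasawa decomposition, left multiplication by $z(t)$ preserves the domain and the measure in (\ref{eqpiece}). It also preserves $\beta_Q$, which is right $G(\Oo_p)$-invariant. It is therefore enough to show that
\[
\int_{\Oo_p^\times}\Phi'_Q(z(t)h)\,dt=0 .
\]
The $G(E_p)$-representation generated by $\mathsf R(h)\Phi'$ lies in the component of $\e$. The linear form $\Psi\mapsto\Psi_Q(1)$ factors through its Jacquet module along $Q$. By the geometric lemma, $z(t)$ acts on every irreducible subquotient of this module by a product of $i$ of the $n$ characters above. Such a product is non-trivial on $\Oo_p^\times$, so the Jacquet module has no non-zero $z(\Oo_p^\times)$-invariant vector. The claim follows.
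\end{proof}

\subsection{A generic orbit}
Let $\mathcal Y=ZN\backslash G$, a quasi-affine variety. Let $\mathcal C$ be the space of smooth functions $\xi$ on $G(\A_E)$, with compact support in $\mathcal Y(\A_E)$, such that
\[
\xi(zutg)=\omega(z)\chi_p(t)\xi(g)\qquad\text{for } z\in Z(\A_E),\ u\in N(\A_E),\ t\in T(\Oo_{E_p}).
\]
For $\xi\in\mathcal C$, the pseudo-Eisenstein series $\Theta_\xi(g)=\sum_{\gamma\in\mathcal Y(E)}\xi(\gamma g)$ has compact support in $X_E$ and is fixed by $\e$. It lies in the Hilbert sum of the $L^2_\chi$ with $\chi$ extending $\chi_p$, and all such $\chi$ are regular.

\begin{lemma}\label{lemorbit}
If $\beta(1)=1$, there is $\xi\in\mathcal C$ with $\mathcal P_\beta(\Theta_\xi)\neq0$.
\end{lemma}
\begin{proof}
We first choose $\gamma_0\in G(E)$. In case (a) we require that the conjugates over $k$ of $\gamma_0^{-1}B\gamma_0$ intersect in $Z$. This holds on a non-empty Zariski open subset of $\operatorname{Res}_{E/k}G$, since only scalars preserve three flags in general position. In case (b) we take $\gamma_0=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$, with $x$ as in \S\ref{seccont}.

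In both cases the geometric stabiliser of $\gamma_0$, for the action of $\PGL_n$ on $\operatorname{Res}_{E/k}\mathcal Y$, is trivial. In case (b) this is because a unipotent element fixing two distinct lines is trivial.

Let $\Sigma$ be the quotient of $\mathcal Y(E)\times\PGL_n(\A)$ by $(\gamma,h)\sim(\gamma\delta,\delta^{-1}h)$, $\delta\in\PGL_n(k)$. Then
\begin{equation}\label{eqSigma}
\mathcal P_\beta(\Theta_\xi)=\int_\Sigma\xi(\gamma h)\beta(h).
\end{equation}
The map $\pi:\Sigma\to\mathcal Y(\A_E)$, $(\gamma,h)\mapsto\gamma h$, is proper. Indeed, if $\gamma h$ stays in a compact set, then $h$ stays in a compact subset of $X_E$, hence of $X_k$. We may thus assume that $h$ is bounded, and then $\gamma$ lies in a finite set.

We compute the preimage of the compact set $C=T(\Oo_{E_p})\gamma_0$. Let $\gamma h\in C$. At a place $v\neq p$, the element $h_v$ carries $\gamma$ to $\gamma_0$. There is only one such element over an algebraic closure, so it is $k$-rational. We may therefore assume that $\gamma=\gamma_0$. Then $h_v=1$ for all $v\neq p$, and $h_p\in\gamma_0^{-1}B(E_p)\gamma_0$.

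In case (a) this gives $h=1$. In case (b) we have $(x,1)h_p=\lambda(x,1)$ for some $\lambda\in E_p^\times$, and after scaling $h_p$ we may assume that $\lambda$ is a unit. Then $h_p\in G(\Oo_p)$, so $\beta(h)=1$. Moreover $\gamma_0h_p\gamma_0^{-1}$ has diagonal $(\bar\lambda,\lambda)$, on which $\chi_p$ takes the value $\eta(\bar\lambda/\lambda)=1$.

Now take $\xi_0\in\mathcal C$ with $\xi_0(\gamma_0)=1$. We have shown that $\xi_0(\gamma h)\beta(h)=1$ on $\pi^{-1}(C)$. As $\pi$ is proper, this function has real part greater than $1/2$ on the preimage of some neighbourhood of $C$. Multiply $\xi_0$ by a non-negative smooth $T(\Oo_{E_p})$-invariant function on $\mathcal Y(\A_E)$, supported in that neighbourhood and positive on $C$. For the resulting $\xi$, the integral (\ref{eqSigma}) has positive real part.
\end{proof}

\begin{thm}\label{thmA}
In cases \textup{(a)} and \textup{(b)}, $\mathcal P_\beta$ is non-zero on $\Pi$ for every $\beta\neq0$.
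\end{thm}
\begin{proof}
Suppose not. By Remark \ref{rmkreg} we may assume that $\beta$ is regularised with $\beta(1)=1$. Let $\xi$ be as in Lemma \ref{lemorbit}, and $f$ as in Proposition \ref{propcont}. The linear form $\Phi\mapsto\mathcal P_\beta(\mathsf R(f)\Phi)$ vanishes on the restrictions of forms in $\Pi$, and it is $L^2$-continuous on bounded functions. By Proposition \ref{propclosure} it vanishes on $\Theta_\xi$.

Take $f=f_\infty\otimes(\e*e_U)$, where $e_U$ is the idempotent of a compact open subgroup fixing $\xi$ and $f_\infty$ runs through an approximate identity. Then $\mathsf R(f)\Theta_\xi\to\Theta_\xi$ uniformly, so $\mathcal P_\beta(\Theta_\xi)=0$. This is a contradiction.
\end{proof}

\section{Local Whittaker integrals for \texorpdfstring{$\GL_2$}{GL2}}\label{seclocal}
From now on $n=2$ and $d=[F:k]\geq71$. We write
\[
a(t)=\begin{pmatrix}t&0\\0&1\end{pmatrix},\qquad u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \bar u(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix}.
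\]
Locally and globally, $\hgt(g)=|t|$ if $g=zu(x)a(t)\kappa$ is an Iwasawa decomposition. Absolute values are normalised. We will use repeatedly the identity
\begin{equation}\label{eqcommute}
\bar u(c)u(x)=u(x/z)\begin{pmatrix}z^{-1}&0\\0&z\end{pmatrix}\bar u(c/z),\qquad z=1+cx .
\end{equation}

By the theorem of Blomer--Brumley \cite{BB}, the exponents of all local components of unitary cuspidal representations of $\GL_2$ have real part at most $7/64$ in absolute value. Since $3/8<1/2-7/64$, a smooth Whittaker function of $\Pi_w$ satisfies
\begin{equation}\label{eqgauge}
|W(g)|\ll_A\hgt(g)^{3/8}(1+\hgt(g))^{-A}
\end{equation}
for all $A$. At a finite place it vanishes when $\hgt(g)$ is large. At almost all places the normalised spherical function is supported on $\hgt(g)\leq1$ and is bounded by $\hgt(g)^{1/4}$.

\subsection{Twisted unipotent averages}
Let $w$ be a finite place of $F$ and $W\in\W(\Pi_w,\psi')$, for a non-trivial character $\psi'$ of $F_w$. For large $R\in|F_w^\times|$ let
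\[
W^{R}(g)=\avg_{|x|\leq R}\psi'(-x)W(gu(x)).
\]
\begin{lemma}\label{lemlocal}
Let $g=a(t)\bar u(c)$ and let $\varepsilon>0$ be small enough. The following hold, with constants depending only on $W$ and $\varepsilon$.
\begin{itemize}
\item[(i)] Suppose $|c|R\leq\varepsilon$ and put $\rho=\max(1,|c|R^2)$. Then
\[
W^R(g)=W(a(t))\avg_{|x|\leq R}\psi'\Big(\frac{tx}{1+cx}-x\Big)\ll\rho^{-1/2},
\]
and this vanishes unless $|t|=1$ and $|t-1|\ll\rho/R$.
\item[(ii)] Suppose $|c|R>\varepsilon$ and put $\tau=|t|/(|c|R)^2$. Then $W^R(g)\ll R^{-1/2}\tau^{1/4}$, and $W^R(g)=0$ unless $\tau\ll1$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $\varepsilon$ so small that $W$ is fixed by all matrices within $\varepsilon$ of the identity. Write $z=1+cx$, and consider first those $x$ with $|c/z|\leq\varepsilon$. Let $M=\min(R,\varepsilon|z/c|^{1/2})$. By (\ref{eqcommute}), for $|s|\leq M$ we have
\[
W(gu(x+s))=\psi'(ts/z^2)\,W(gu(x)).
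\]
Here both sides vanish unless $|t/z^2|\ll1$, in which case the error term $ts^2c/z^3$ in the phase is negligible for small $\varepsilon$. Moreover $|z|$ is constant on the ball of radius $M$ around $x$. Hence this ball contributes nothing to $W^R(g)$ unless
\begin{equation}\label{eqstat}
|t/z^2-1|\ll M^{-1}.
\end{equation}

(i) For all $x$ we have $|z-1|\leq\varepsilon$, so the formula follows from (\ref{eqcommute}). We have $M\asymp R\rho^{-1/2}\gg R^{1/2}$. Thus (\ref{eqstat}) gives $|t|=1$ and $|t-1|\ll\max(M^{-1},|c|R)\ll\rho/R$. If $\rho>1$, it also confines $x$ to a ball of radius $O(1/(M|c|))$, whose relative measure is $O(\rho^{-1/2})$.

(ii) Put $y=z/c=x+c^{-1}$ and $\Lambda=|t/c^2|=\tau R^2$. Then $|y|\ll R$ and $\hgt(gu(x))=\Lambda/\max(1,|y|)^2$, which gives the assertion on the support. Let $C$ be a large constant. By (\ref{eqgauge}), the range $|y|\leq C$ contributes $O(\Lambda^{1/4}/R)$.

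For $|y|>C$ we have $M\asymp|y|^{1/2}$, and (\ref{eqstat}) forces $|y|=\Lambda^{1/2}$ and $|y^2-t/c^2|\ll|y|^{3/2}$. So $y$ lies in at most two balls of radius $O(\Lambda^{1/4})$. Since $W$ is bounded, these also contribute $O(\Lambda^{1/4}/R)=O(R^{-1/2}\tau^{1/4})$.
\end{proof}

\subsection{A limit formula}
Fix $\nu\in F^\times$ and write $\psi_\nu(x)=\psi(\nu x)$. Let $v$ be a finite place of $k$, with uniformiser $\varpi$ and residue field of order $q$. Let $\Oo$ be the maximal order of $F_v$. For a pure tensor $W$ in the $\psi_\nu$-Whittaker model of $\bigotimes_{w\mid v}\Pi_w$, we let
\begin{equation}\label{eqWm}
W_m(g)=\avg_{x\in\varpi^{-m}\Oo}\psi_\nu(-x)W(gu(x)),\qquad R=q^m .
\end{equation}
We write $\mathcal Y_v=Z(k_v)N(k_v)\backslash G(k_v)$, and use the same notation for any set of places.

\begin{prop}\label{proplimit}
We have $\int_{\mathcal Y_v}|W_m|\ll R^{-3}$. Moreover there is a constant $c_v>0$ with the following property. Let $b_m$ be uniformly bounded measurable functions on $G(k_v)$ such that $W_mb_m$ is defined on $\mathcal Y_v$. Suppose that, for every $(s,r)\in k_v^2$, the values $b_m(a(1+\varpi^ms)\bar u(\varpi^{2m}r))$ tend to the same limit $b$. Then
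\[
\lim_{m\to\infty}R^3\int_{\mathcal Y_v}W_m(h)b_m(h)\,dh=c_v\,W(1)\,b .
\]
\end{prop}
\begin{proof}
We use the coordinates $h=a(t)\bar u(c)$, in which $dh$ is a multiple of $|t|^{-1}d^\times t\,dc$. We multiply the bounds of Lemma \ref{lemlocal} over the places $w\mid v$. The range $|c|R>\varepsilon$ contributes
\[
\ll R^{-d/2}\int_{|c|R>\varepsilon}(|c|R)^{-2}\,dc\ \sum_{j\geq0}q^{-j(d/4-1)}\ll R^{-d/2-1}=o(R^{-3}).
\]
In the remaining range we put $t=1+\varpi^ms$ and $c=\varpi^{2m}r$. The measure becomes a constant times $R^{-3}ds\,dr$. The function $W_m$ is $O(\max(1,|r|)^{-d/2})$ and is supported on $|s|\ll\max(1,|r|)$, so it has an integrable majorant independent of $m$. By the formula in Lemma \ref{lemlocal}(i), it converges pointwise to $W(1)I(s,r)$, where
\[
I(s,r)=\avg_{x\in\Oo}\psi_k\big(s\,l(x)-r\,\mathsf q(x)\big),\qquad l(x)=\tr(\nu x),\quad\mathsf q(x)=\tr(\nu x^2).
\]
Dominated convergence gives both assertions, with $c_v$ a positive multiple of $\iint I$.

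It remains to see that this integral is positive. The integrable function $I$ is the Fourier transform of the pushforward of the Haar measure of $\Oo$ under $(l,-\mathsf q)$. This pushforward therefore has a continuous density, and $c_v$ is a positive multiple of its value at $0$. The restriction of $\mathsf q$ to $\ker l$ has rank at least $d-2\geq5$. So it has an isotropic vector $x_0\in\Oo$ outside its radical. The map $(l,-\mathsf q)$ is a submersion at $x_0$, and hence the density at $0$ is positive.
\end{proof}

\subsection{A mixing estimate}
\begin{lemma}\label{lemmix}
Let $\sigma$ be an irreducible generic unitary representation of $\PGL_2(k_v)$ whose exponents satisfy the bound $7/64$. If $e\in\sigma$ is fixed by $\bar u(\varpi^j\Oo_v)$ and $m\geq j$, then
\[
\Big\|\avg_{x\in\varpi^{-m}\Oo_v}\sigma(u(x))e\Big\|\ll q^{-0.39(m-j)}\|e\|,
\]
with a constant independent of $\sigma$.
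\end{lemma}
\begin{proof}
We use the Kirillov model $L^2(k_v^\times)$ for an unramified additive character. The average is then the restriction to $|y|\leq q^{-m}$. Write $e=\sigma\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)e'$. Then $e'$ is fixed by $u(\varpi^j\Oo_v)$, so it is supported on $|y|\leq q^j$.

By orthogonality we may assume that $\Oo_v^\times$ acts on $e'$ by a character $\chi^{-1}$, which we extend by $\chi(\varpi)=1$. The local functional equation \cite{JL} gives, up to a sign,
\[
e(\varpi^l)=\sum_{i\geq-j}\gamma_{l+i}\,e'(\varpi^i),\qquad\text{where}\quad\gamma(\tfrac12+s,\sigma\otimes\chi)=\sum_l\gamma_lq^{ls}\quad(\operatorname{Re}s=0).
\]
The $\gamma$-factor equals $\epsilon\,q^{-cs}L(\frac12-s,\sigma\otimes\chi^{-1})/L(\frac12+s,\sigma\otimes\chi)$, with $|\epsilon|=1$ and $c\geq0$. Each $L$-factor has at most two parameters, of absolute value at most $q^{7/64}$. Thus $\gamma_l\ll(l+1)q^{-25l/64}\ll q^{-0.39\,l}$ for $l\geq0$. We conclude by applying Cauchy--Schwarz and summing over $l\geq m$.
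\end{proof}

\subsection{Archimedean zeta integrals}
In the next proof we regard an Asai or Rankin--Selberg zeta integral as an equivariant map to a principal series. This is a standard device; see for instance \cite[\S4.2]{Gro} for its use at finite places.
\begin{lemma}\label{lemarch}
Let $\alpha\in k$ and let $b$ be a bounded continuous function on $G(k_\infty)$ with $b(zu(x)h)=\omega(z)^{-1}\psi_k(-\alpha x)b(h)$. Suppose that
\[
\int_{\mathcal Y_\infty}W(a(\nu)h)\,b(h)\,dh=0
\]
for all $W\in\W(\Pi_\infty,\psi)$ and all $\nu\in F^\times$ of trace $\alpha$. Then $b=0$.
\end{lemma}
\begin{proof}
By weak approximation and (\ref{eqgauge}), the integral vanishes for all $\nu\in F_\infty^\times$ of trace $\alpha$. Write $F_\infty=F'\times F''$, with $F'$ free of rank $2$ over $k_\infty$, and accordingly $\Pi_\infty=\Pi'\otimes\Pi''$. Choose $\delta\in F'^\times$ of trace $0$ and $\nu''\in F''^\times$ of trace $\alpha$. For $W''\in\W(\Pi'',\psi)$, the function $f(h)=W''(a(\nu'')h)b(h)$ is left $N(k_\infty)$-invariant.

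Let $\chi$ be a unitary character of $k_\infty^\times$. Take $W=W'\otimes W''$ and $\nu=(s\delta,\nu'')$, and integrate over $s\in k_\infty^\times$ against $\chi(s)|s|^{-1/2}d^\times s$. Everything converges absolutely by (\ref{eqgauge}). The Iwasawa decomposition gives $\int_{K_\infty}\zeta_{W'}(\kappa)f_\chi(\kappa)\,d\kappa=0$, where
\[
\zeta_{W'}(h)=\int_{k_\infty^\times}W'(a(s\delta)h)\chi(s)|s|^{-1/2}d^\times s,\qquad f_\chi(h)=\int_{k_\infty^\times}f(a(t)h)\chi^{-1}(t)|t|^{-1/2}d^\times t .
\]
The map $W'\mapsto\zeta_{W'}$ is $G(k_\infty)$-equivariant, with values in a unitary principal series. It is non-zero, since the Kirillov model contains $C_c^\infty(F'^\times)$. Unitary principal series of $\GL_2$ are irreducible, so its image is dense. As $f_\chi$ lies in the dual principal series, we get $f_\chi=0$.

This holds for all $\chi$, so $f=0$. Since $W''$ is arbitrary, $b=0$.
\end{proof}

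\section{Non-vanishing of periods (large degree case)}\label{seclarge}
Fix $\nu\in F^\times$. Choose a finite place $p$ of $k$ which splits completely in $F$ and above which $\Pi$ and $\psi_\nu$ are unramified. We use the notation $\varpi,q,\Oo,R=q^m$ of the previous section for $v=p$. Let $\varphi\in\Pi$ be a pure tensor fixed by $G(\Oo)$, with $\psi_\nu$-Whittaker function $W=W_pW^p$, normalised by $W_p(1)=1$. We define
\[
\varphi_m(g)=\avg_{x\in\varpi^{-m}\Oo}\psi_\nu(-x)\,\varphi(gu(x)).
\]
Its Whittaker function is $W_m=(W_p)_mW^p$. For $h\in G(\A)$ we put
\[
y(h)=\hgt(h\,a(\varpi^{-m})),\qquad Y=R^{0.39},
\]
the height being taken over $k$. For large $m$, the set $Z(\A)B(k)\backslash\{y>Y\}$ injects into $X_k$. We call its image the \emph{cusp}. Implied constants are independent of $m$.

\subsection{Away from the cusp}
\begin{prop}\label{proplow}
If $h\in X_k$ is not in the cusp, then $\varphi_m(h)\ll R^{-0.0425\,d}$.
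\end{prop}
\begin{proof}
Let $r=\lceil0.085\,m\rceil$ and $S=q^r$. Write $\mathsf A$ for the untwisted average over $u(\varpi^{-m}\Oo)$, and put $f=|\varphi_r|^2$, a function on $X_F$. Since $\varphi_m$ is also the twisted average of $\varphi_r$, Cauchy--Schwarz gives $|\varphi_m|^2\leq\mathsf Af$.

The Kirillov function of $\varphi_r$ at $p$ is $\ch(1+\varpi^r\Oo)$. Hence, for any fixed $D$ in the archimedean enveloping algebra, $\|D\varphi_r\|_2\ll S^{-d/2}$ and $\|D\varphi_r\|_\infty\ll1$. It follows that
\[
\|f\|_1\ll S^{-d},\qquad\|Df\|_2\ll S^{-d/2}.
\]
Write $f=f_1+f_0$, where $f_1$ is the projection to the span of the quadratic characters of the determinant. Only boundedly many of these occur, so $\mathsf Af_1=f_1\ll S^{-d}$.

By (\ref{eqcommute}), $\varphi_r$ is fixed by $a(1+\varpi^r\Oo)$ and by $\bar u(\varpi^{2r}\Oo)$; hence so is $f_0$. All local components in the spectral decomposition of $f_0$ satisfy the hypotheses of Lemma \ref{lemmix}. Applying it at the $d$ places above $p$, we get
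\begin{equation}\label{eqL2}
\|D\mathsf Af_0\|_2\ll(S^2/R)^{0.39\,d}\,S^{-d/2}.
\end{equation}

Next, $\mathsf Af_0$ is fixed by $u(\varpi^{-m}\Oo)$, by $a(1+\varpi^r\Oo)$ and by $\bar u(\varpi^{m+r}\Oo)$. For the last group, use (\ref{eqcommute}) and the fact that $x\mapsto x/(1+cx)$ preserves $\varpi^{-m}\Oo$ and its measure. So $\Psi(g)=\mathsf Af_0(g\,a(\varpi^m))$ is right invariant under a subgroup of index $O(S^{2d})$ in $G(\Oo)$, and its level away from $p$ is fixed. By the Sobolev inequality,
\[
|\Psi(g)|^2\ll S^{2d}\sum_D\int_\Omega|D\Psi(gg')|^2\,dg',
\]
for a fixed finite set of $D$ and a fixed compact neighbourhood $\Omega$ of $1$ in $\PGL_2(\A_F)$.

We take $g=h\,a(\varpi^{-m})$. By hypothesis it has a representative in a fixed Siegel set whose height over $F$ is at most $Y^d$. The fibres of $\Omega\to X_F$, $g'\mapsto gg'$, therefore have $O(Y^d)$ elements. Combining this with (\ref{eqL2}), we obtain
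\[
|\varphi_m(h)|^2\ll S^{-d}+\big((S^2/R)^{0.39}S^{1/2}Y^{1/2}\big)^d\ll R^{-0.085\,d}+R^{-0.0862\,d}.\qedhere
\]
\end{proof}

\subsection{In the cusp}
Here we use the Fourier expansion $\varphi_m(h)=\sum_{\mu\in F^\times}W_m(a(\mu)h)$.
\begin{prop}\label{prophigh}
For almost all $h\in G(\A)$ with $y(h)>Y$,
\[
\sum_{\mu\in F\smallsetminus k}|W_m(a(\mu)h)|\ll R^{-0.0425\,d}.
\]
\end{prop}
\begin{proof}
We may assume that $h_p=a(t)\bar u(c)$. Writing $y=y(h)$, we have
\[
y/R=\hgt(h^p)\,|t|\,\max(1,|c|R)^{-2}.
\]
Let $\rho=\max(1,|c|R^2)$ in case (i) of Lemma \ref{lemlocal}, and $\rho=R$ in case (ii). We use that lemma above $p$, and the bound $\hgt^{1/4}$ at the other places. By the product formula, each term is
\begin{equation}\label{eqterm}
\ll_A\rho^{-d/2}(y/R)^{d/4}\prod_{w\mid\infty}\big(1+\hgt_w(a(\mu)h)\big)^{-A}.
\end{equation}
In case (i) we have used that $|\mu t|_w=1$ for all $w\mid p$.

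We now count the non-zero terms for which the archimedean heights in (\ref{eqterm}) are at most $L$, for $L\geq1$. Write $\mu=\sum\mu_ie_i$ in a fixed basis of $F/k$ with $e_1=1$. For $v\neq p$ we have $|\mu_i|_v\leq C_v/\hgt(h_v)$, where $C_v=1$ for almost all $v$, $C_v\ll1$ for finite $v$, and $C_v\ll L$ for $v\mid\infty$. At $p$, the support conditions of Lemma \ref{lemlocal} give
\[
|\mu_1-t^{-1}|,\,|\mu_2|,\dots,|\mu_d|\ll\frac{\rho}{R|t|}\quad\text{in case (i)},\qquad
|\mu_1|,\dots,|\mu_d|\ll\frac{(|c|R)^2}{|t|}\quad\text{in case (ii)}.
\]
So in both cases $\mu_2,\dots,\mu_d$ lie in an adelic box centred at $0$, of volume $\mathcal V\ll L^{[k:\Q]}\rho/y$, and $\mu_1$ lies in a translate of it. Each such box contains $O(1+\mathcal V)$ points of $k$. Since $\mu\notin k$, one of $\mu_2,\dots,\mu_d$ is non-zero, and the product formula forces $\mathcal V\gg1$. The number of terms is therefore $O(\mathcal V^d)$.

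Summing over $L=2^j$, with $A$ large, we find that the whole sum is
\[
\ll\big(\rho^{1/2}R^{-1/4}y^{-3/4}\big)^d\leq\big(R^{1/4}Y^{-3/4}\big)^d=R^{-0.0425\,d}.\qedhere
\]
\end{proof}

\subsection{The main term}
For $\alpha\in k$ we write $\beta_\alpha(h)=\int_{k\backslash\A}\beta(u(x)h)\psi_k(\alpha x)\,dx$.
\begin{prop}\label{propmain}
Let $\beta$ be regularised and let $W_\infty\in\W(\Pi_\infty,\psi)$ be a pure tensor. Suppose that $\mathcal P_\beta$ vanishes on all forms in $\Pi$ with archimedean component $W_\infty$. Then for every $\nu\in F^\times$, with $\alpha=\tr_{F/k}\nu$,
\[
\int_{\mathcal Y_\infty}W_\infty(a(\nu)h)\,\beta_\alpha(h)\,dh=0 .
\]
\end{prop}
\begin{proof}
Take $p$ and $\varphi$ as above, with the given archimedean component. By the bounds recalled in \S\ref{seclocal}, $|W^p|$ is integrable on $\mathcal Y^p$, the product of the $\mathcal Y_v$ for $v\neq p$. Its local integrals are $1+O(q_v^{1-d/4})$ at almost all places.

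Since $0.0425\cdot71>3$, the bounds of Propositions \ref{proplow} and \ref{prophigh} are $o(R^{-3})$. Only the terms $\mu\in k^\times$ in the cusp remain. Unfolding them, we get
\[
0=R^3\,\mathcal P_\beta(\varphi_m)=R^3\int_{\mathcal Y^p}\int_{\mathcal Y_p}\ch(y>Y)\,W_m(h)\,\beta_\alpha(h)\,dh_p\,dh^p+o(1).
\]
For fixed $h^p,s,r$ and $h_p=a(1+\varpi^ms)\bar u(\varpi^{2m}r)$, we have $y(h)=R\hgt(h^p)>Y$ once $m$ is large. Proposition \ref{proplimit} and dominated convergence then give
\begin{equation}\label{eqawayp}
\int_{\mathcal Y^p}W^p(h)\,\beta_\alpha(h)\,dh=0 .
\end{equation}

Let $\mathcal S$ be a large finite set of finite places containing $p$. Take $W$ to be normalised spherical at the finite places outside $\mathcal S$, and such that $W_v(1)=1$ for $v\in\mathcal S$. For each $v\in\mathcal S\smallsetminus\{p\}$ in turn, replace $W_v$ in (\ref{eqawayp}) by the vectors (\ref{eqWm}) and apply Proposition \ref{proplimit}. As $c_v\neq0$, we find that (\ref{eqawayp}) remains true with the places of $\mathcal S$ omitted from the integral.

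Finally let $\mathcal S$ increase. On the compact set coming from the groups $G(\Oo_v)$, $v\notin\mathcal S$, which has measure one, the integrand depends only on $h_\infty$. Its complement contributes $O\big(\sum_{v\notin\mathcal S}q_v^{1-d/4}\big)$, which tends to $0$.
\end{proof}

\begin{thm}\label{thmB}
If $n=2$ and $[F:k]\geq71$, then $\mathcal P_\beta$ is non-zero on $\Pi$ for every $\beta\neq0$.
\end{thm}
\begin{proof}
Suppose not. By Remark \ref{rmkreg} we may take $\beta$ regularised with $\beta(1)=1$. Then $\beta_\alpha(1)\neq0$ for some $\alpha\in k$. Pure tensors span a dense subspace of $\W(\Pi_\infty,\psi)$. So by Proposition \ref{propmain}, the restriction of $\beta_\alpha$ to $G(k_\infty)$ satisfies the hypotheses of Lemma \ref{lemarch}. It is therefore zero, a contradiction.
\end{proof}

\subsection{An application to Hilbert modular forms}
Let $k=\Q$, with $\psi_k(x)=e^{2\pi ix}$ on $\mathbb R$. Let $F$ be totally real and let $\Pi$ be generated by a holomorphic Hilbert cuspidal eigenform of weight $(k_1,\dots,k_d)$, in the unitary normalisation. We write $\Pi^{\mathrm{hol}}$ for the forms in $\Pi$ whose archimedean component is the lowest weight vector $W_\infty$. Recall that
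\[
W_\infty(a(y))=\prod_iy_i^{k_i/2}e^{-2\pi y_i}
\]
for totally positive $y$, and that it vanishes for the other $y$. Let $\ell=\sum k_i$. Let $S_\ell(\omega)$ be the space of holomorphic cusp forms on $G(\Q)\backslash G(\A)$ of weight $\ell$, central character $\omega|_{\A^\times}$ and arbitrary level.

\begin{cor}\label{corhilbert}
If $d\geq71$, the restriction map $\Pi^{\mathrm{hol}}\to S_\ell(\omega)$ is surjective.
\end{cor}
\begin{proof}
The image is a subrepresentation of the admissible unitary $G(\A_f)$-representation $S_\ell(\omega)$. If it is proper, there is a non-zero $g\in S_\ell(\omega)$ orthogonal to it. Put $\beta=\bar g$. After translating $g$ by $G(\A_f)$, we may assume that there are $\alpha>0$ and $c\neq0$ with $\beta_\alpha(a(y))=c\,y^{\ell/2}e^{-2\pi\alpha y}$ for real $y>0$.

Take $\nu=\alpha/d$. The integrand in Proposition \ref{propmain} is right $\mathrm{SO}(2)$-invariant, and the integral is a non-zero multiple of
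\[
\int_0^\infty y^{\ell-1}e^{-4\pi\alpha y}\,d^\times y>0 .
\]
This contradicts the proposition.
\end{proof}

\end{document}
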